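# Universality of the limit distributions for KPZ growth with spatially homogeneous initial conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chhita, Ferrari and Spohn found that TASEP with spatially homogeneous initial data has a one-parameter family of limit laws $F^{(\sigma)}$, and argued that this family is universal. We prove this for all finite-range lattice gases with Bernoulli invariant measures and a parabolic current–density relation, under a mild ellipticity condition. The rates are fixed and need not be solvable, attractive or close to those of TASEP. More generally, we show that such a gas has the same KPZ limit as TASEP from every deterministic height profile which is Hölder-$\frac12$ up to logarithms. In particular, flat data lead to the GOE Tracy–Widom law and the Airy$_1$ process.

## 1 Introduction

A one-dimensional interface in the Kardar–Parisi–Zhang (KPZ) class is expected to forget its growth rule but to keep a trace of its initial state. For statistically homogeneous initial slopes this trace should be a single number, the diffusion coefficient $\sigma^2$ of the initial height. Chhita, Ferrari and Spohn [CFS] proved that for the totally asymmetric simple exclusion process (TASEP) the limit law is
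$$F^{(\sigma)}(s)=\mathbb P\Big(\sup_{x\in\mathbb R}\{\sqrt2\,\sigma B(x)+\mathcal A_2(x)-x^2\}\le s\Big).$$
Here $B$ is a two-sided Brownian motion and $\mathcal A_2$ an independent Airy$_2$ process. The values $\sigma=0$ and $\sigma=1$ give the GOE Tracy–Widom and Baik–Rains laws.

We are concerned with the other half of the prediction, that the growth rule is forgotten. A general rule has no exact formulas. It is also not attractive, so ordered interfaces do not stay ordered and one cannot sandwich the initial data between stationary ones. Finally, data with $\sigma\ne1$ have positive relative entropy per site, which puts them out of reach of equilibrium estimates.

Our main result, Theorem 2.2, covers lattice gases whose stationary current is a parabola in the density. An example is TASEP with additional symmetric exchanges at an arbitrary rate depending on the surrounding sites. We show that the heights of such a gas and of TASEP, started from the same configuration, have asymptotically the same law. The limit $F^{(\sigma)}$ follows for every $\sigma\geq0$.

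The proof rests on two mechanisms. First, the future of a TASEP interface is sensitive to the present only at peaks, and its past only at valleys. A local change of the rates pairs these two sensitivities, so it has no effect at first order. A Newton iteration extends this to changes of any size (Section 4). Second, a window of the KPZ size loses all its entropy except for a power of $\log t$ (Section 3). The two statements support each other in an induction over time.

The closest work is that of Quastel and Sarkar [QS], who compare exclusion processes with TASEP through Dirichlet forms. As explained in [DZ], for non-integrable processes this gives the KPZ fixed point of [MQR] in a perturbative regime and for random initial data. Our starting point is the same comparison, which builds on the sector condition [Va] and on [QV1]. Lattice gases with Bernoulli invariant measures were studied in [QV2]. General initial data for ASEP and the stochastic six-vertex model are treated in [ACH], using integrability and monotonicity. The paper [KSZ] obtains KPZ exponents for a class of monotone recursions, and reports preliminary preprints on universality in first and last passage percolation. Those models are also monotone.

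The parabolic current is a real restriction, needed for Lemma 2.5. We do not treat general currents, densities other than $\frac12$, or step initial data.

## 2 Convergence to the variational formula

### 2.1 Lattice gases and TASEP

A lattice gas is a Markov process on $\{0,1\}^{\mathbb Z}$ with generator $L=\sum_xL_x$. The $L_x$ are the translates of one Markov generator, which rearranges the occupation variables $\eta_y$ in a finite block at rates depending only on that block.

**Assumption 2.1.**

1. The Bernoulli measures are invariant.
2. If $\eta_0\ne\eta_1$, then the transition exchanging $\eta_0$ and $\eta_1$, or its inverse, has positive rate.
3. The stationary current at density $\rho$ is $\mathsf j(\rho)=\rho(1-\rho)$.

Any nonzero multiple of $\rho(1-\rho)$ reduces to this one by a time change and a reflection.

Put $\xi_x=2\eta_x-1$. The height $h_s$ has increments $h(x)-h(x-1)=\xi_x$, with $h_0(0)=0$. A particle passing from $x$ to $x+1$ lowers $h(x)$ by $2$. This is minus the height of [CFS]. We write $\bar h_s=h_s+s/2$.

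**Theorem 2.2.** *Let $L$ satisfy Assumption 2.1, and fix $k\in\mathbb N$ and $A_0,B_0>0$. There is a $C$ such that the following holds for $t\ge3$. Suppose that*
$$|h_0(x)-h_0(y)|\le(\log t)^{A_0}|x-y|^{1/2}\quad\text{for }|x|,|y|\le t^2,\ |x-y|\le t^{2/3}.\tag{2.1}$$
*Let $|x_i|\le t^{2/3}(\log t)^{A_0}$, and let $g:\mathbb R^k\to[-1,1]$ be $1$-Lipschitz. Then*
$$\Big|\mathbb E^L_{h_0}\,g\big((t^{-1/3}\bar h_t(x_i))_{i\le k}\big)-\mathbb E^{\rm TASEP}_{h_0}g\big((t^{-1/3}\bar h_t(x_i))_{i\le k}\big)\Big|\le C(\log t)^{-B_0}.$$

**Corollary 2.3.** *Let $L$ satisfy Assumption 2.1.*

*(a) Let the initial configuration be translation invariant. Suppose that $\ell^{-1/2}h_0(\lfloor\ell\,\cdot\rfloor)\Rightarrow\sigma B$, and that $\mathbb P(|h_0(n)|\ge x\sqrt n)\le Ce^{-x^c}$ for some $C,c>0$ and all $n,x$. Then*
$$\lim_{t\to\infty}\mathbb P\big(\bar h_t(0)\le s(t/2)^{1/3}\big)=F^{(\sigma)}(s).$$

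*(b) Suppose that (2.1) holds and that $(t/2)^{-1/3}h_0(2(t/2)^{2/3}x)$ converges locally uniformly, with a uniform linear bound. Then $(t/2)^{-1/3}\bar h_t(2(t/2)^{2/3}x)$ converges in finite-dimensional distributions to the KPZ fixed point at time one, started from the limiting profile. For bounded $h_0$ this is the rescaled Airy$_1$ process.*

*Proof.* In (a), a union bound gives (2.1) with probability tending to one. For TASEP, (a) is [CFS, Theorem 2.2] and (b) is the convergence theorem of [MQR]. Theorem 2.2 transfers both to $L$. ∎

**Remark 2.4.** Part (a) includes the Markov chains simulated in [CFS]. A simple non-attractive gas satisfying Assumption 2.1 exchanges $\eta_x$ and $\eta_{x+1}$ at rate $\eta_x(1-\eta_{x+1})+\lambda\eta_{x-1}\eta_{x+2}$, for any $\lambda>0$.

**Conventions.** The final time $t$ is large, $N$ is a power of two with $t^2\le N<2t^2$, and $\Lambda=\log N$. The constants $C,c$, and those in $\lesssim$, do not depend on $t$. A quantity is *negligible* if it is $O(e^{-c\Lambda^3})$. An event holds *with overwhelming probability* (w.o.p.) if it fails with negligible probability. By the finite speed of propagation we may work on a ring of $N$ sites.

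Let $\mu$ be the Bernoulli$(\frac12)$ measure. Let $\mathfrak m$ be $2^{-N}$ times counting measure on height profiles with $h(0)$ even. Norms and scalar products refer to $L^2(\mathfrak m)$. *Window $Z$* means $[-Z,Z]$, and $E_Z$ is conditional expectation given the heights there.

Let $h^x$ be $h$ with a local maximum at $x$ lowered by $2$, and $h^x=h$ if there is no such maximum. Put
$$\nabla_xw(h)=w(h^x)-w(h),\qquad\Gamma(w)=\sum_x|\nabla_xw|^2,\qquad D(w)=\|w\|_D^2=\int\Gamma(w)\,d\mathfrak m .$$
The TASEP generator is $L^0=\sum_x\nabla_x$. We write $M=L-L^0$, $P_s=e^{sL^0}$ and $Q_s=e^{sL}$. Assumption 2.1 gives $-\langle w,Lw\rangle\asymp D(w)$. We freely use the entropy inequality, the entropy production bound, and the Poincaré inequality with constant $C\ell^2$ for exchanges in a block of length $\ell$; see [KL].

**Lemma 2.5.** *There is an $n_0$ such that $M=\sum_xM_x$, where $M_x$ acts on the block $[x-n_0,x+n_0]$, conserves its particle number, and satisfies $M_x1=M_x^*1=0$. Let $\delta_xu(h)$ be the oscillation of $u$ over the rearrangements of $[x-2n_0,x+2n_0]$. Then*
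$$|\langle u,Mw\rangle|\lesssim\sum_x\langle\delta_xu,|\nabla_xw|\rangle\lesssim\|u\|_D\|w\|_D.\tag{2.2}$$

*Proof.* Expand the local function $(L_x-\nabla_x)^*1$ in products of the $\xi_y$. Invariance of $\mu$ says that the coefficients in each translation class sum to zero. So this function equals $\psi_x-\psi_{x+1}$ for the translates of a local $\psi$.

Testing against $\sum_yy(\eta_y-\rho)$ shows that the currents of $L$ and $L^0$ differ by $\pm\rho(1-\rho)\frac d{d\rho}\mathbb E_\rho\psi$. We may therefore take $\mathbb E_\rho\psi=0$ for all $\rho$. Then $\psi$ has mean zero at each fixed particle number in its block.

Let $B_xw$ be the average of $\psi_xw$ over the permutations of that block. Then $B_x1=0$ and $B_x^*1=\psi_x$, so $M_x=L_x-\nabla_x-B_x+B_{x+1}$ has the required properties. On each class of rearrangements, $\langle u,M_xw\rangle$ is bounded by a constant times the product of the oscillations of $u$ and $w$. This gives (2.2). ∎

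We next recall what we need about TASEP. Attach rate one Poisson clocks to the sites. A *path* runs forward in time, makes instantaneous steps $\pm1$, and may not sit at a site when its clock rings. Its weight is minus its number of steps. Let $d(x,s;y,s')$ be the largest weight of a path from $(x,s)$ to $(y,s')$.

Let $\Psi_\tau(x)=x^2/2\tau$ for $|x|\le\tau$ and $\Psi_\tau(x)=|x|-\tau/2$ otherwise. The Hopf–Lax semigroup is $S_\tau h(y)=\max_{x\in\mathbb R}(h(x)-\Psi_\tau(y-x))$, with $h$ interpolated linearly.

**Proposition 2.6.** *(a) TASEP is given by $h_{s'}(y)=\max_x(h_s(x)+d(x,s;y,s'))$.*

*(b) Let $\tau\le t$ and $\Lambda^2\tau^{1/3}\le m\le C\tau$. With probability at least $1-\exp(-cm^{3/2}\tau^{-1/2})$,*
$$\big|d(x,s;y,s')+\tfrac12(s'-s)+\Psi_{s'-s}(y-x)\big|\le m\quad\text{for all }x,y\text{ and }0\le s<s'\le\tau .$$
*On this event $\|\bar h_\tau-S_\tau h_0\|_\infty\le m+2$ for every $h_0$.*

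*(c) Let $|\theta|\le\frac12$, $\Lambda^{20}\le\tau\le t$ and $r=\tau^{2/3}$. There are two-sided $\pm1$ walks $B^\pm$, with $B^\pm(0)=0$ and drifts $\theta\pm\Lambda^3r^{-1/2}$, such that $B^-|_{[0,\infty)}$ is independent of $B^+|_{(-\infty,0]}$ and the following holds w.o.p. For all $x$ with $|x-\theta\tau|\le2\Lambda^2r$, the increments of $d(x,0;\cdot,\tau)$ on $[-r,r]$ lie between those of $B^-$ and $B^+$.*

*Proof.* (a) A ring at $x$ replaces $h(x)$ by $\max(h(x-1),h(x+1))-1$.

(b) By [Jo], $\mathbb P(d(0,0;y,s)\le-|y|-2i)$ is the probability that the top eigenvalue of an $i\times i'$ complex Wishart matrix is at most $s$, where $i'=i+|y|$. Put $\lambda_i=(\sqrt i+\sqrt{i'})^2$ and $E=\epsilon\sqrt{ii'}$, with $\epsilon\leq 1$. By [LR, Theorem 2], the eigenvalue exceeds $(1+\epsilon)\lambda_i$ with probability at most $C\exp(-c\min(E,E^{3/2}i^{-1/2}))$. It is below $(1-\epsilon)\lambda_i$ with probability at most $C\exp(-c\min(E^2,E^3/i))$. Since $\partial_i\log\lambda_i=(ii')^{-1/2}$, a deviation $m$ of $d$ requires $E\gtrsim m$. Take a union bound over integer space-time points, and use Poisson bounds in between.

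(c) This is the comparison with stationarity of [CP], in the two-sided form used in [BBS]. Run two TASEPs with the stated drifts and the same clocks, started from their joint stationary measure. Let $B^\pm$ be their profiles at time $\tau$. By [An, FM], the denser configuration is the service process and the other the departure process of a queue whose time runs from right to left. This gives the independence. By (b), w.o.p. their maximizing paths to $[-r,r]$ start within $\Lambda^2r$ of $\theta\tau\pm\Lambda^3r$. Path crossing now orders the increments. ∎

### 2.2 Proof of Theorem 2.2

We use four ingredients, all proved later. The first says that information does not travel much beyond the KPZ scale.

**Proposition 2.7.** *Let $\tau\le t$, $Y\le2Z\le N/50$ and $\Lambda^4\le K\le\min(2Z,\Lambda^{-5}Z^3\tau^{-2})$. If $|G|\le1$ depends only on the heights in window $Y$, then for $s\le\tau$*
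$$\int_{|h(0)|\le N}|Q_sG-E_{Y+Z}Q_sG|\,d\mathfrak m\le e^{-cK\log\Lambda}.$$

The second says that the process cannot stay in a small set while its height remains under control.

**Proposition 2.8.** *Let $t^{1/5}\le\tau\le t$, $\tau^{1/3}\le m\le t$, and let $Z\in[\tau^{2/3},N/50]$ be a power of two. Let $K\ge\Lambda^{110}Zm/\tau$, and let $A$ be an event of $\eta$ in window $Z$ with $\mu(A)\le e^{-K}$. For every function $\varphi$, under the process started from $\mathfrak m$, the event*
$$\{\eta_s\in A\text{ for all }s\le\tau\}\cap\{|h_0-\varphi|\le m\text{ and }|\bar h_\tau-\varphi|\le m\text{ on window }Z\}$$
*has measure at most $e^{-c\Lambda K}$.*

For the third, say that $G$ is of *max type* if
$$G(h)=\mathbb E\,g\big(\max_x(h(x)+D_1(x)),\dots,\max_x(h(x)+D_k(x))\big),$$
where $g$ is $1$-Lipschitz and the $D_i$ are random functions with values in $[-\infty,\infty)$. By Proposition 2.6(a), this class is preserved by $P_s$, and also by the TASEP flow for fixed clocks. Lowering one site changes a maximum only if that site is the unique maximizer. Hence
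$$\sum_x|\nabla_xG|\lesssim1.\tag{2.3}$$

**Proposition 2.9.** *Fix $c_1>0$ and put $\varepsilon=\exp(-\frac12(\log\Lambda)^2)$. Let $\tau\le t$ be an integer and $\Lambda^4\le K\le\tau t^{-c_1}$. Each of the following holds for all $h$ with $|h(0)|\le N$, outside a set of measure $e^{-K}$.*

*(a) For a given $G$ of max type and a given $\tau'\le\tau$, $|Q_{\tau'}G(h)-P_{\tau'}G(h)|\le\varepsilon K^{2/3}\tau^{1/3}$.*

*(b) For the process started from $h$, w.o.p. $|\bar h_\tau(0)-S_\tau h(0)|\le\Lambda^6(1+\varepsilon K^{2/3})\tau^{1/3}$.*

The last ingredient starts the induction. Put $t_0=t^{1/4}$.

**Proposition 2.10.** *There is a $\gamma\in(0,\frac12)$ such that, under (2.1), w.o.p. $\|\bar h_s-h_0\|_\infty\le s^{1-\gamma}$ for all $s\in[t_0,8t_0]$.*

*Proof of Theorem 2.2.* Put $a=228$, $A_1=2A_0+a+20$, and
$$m(s)=64t_0^{1-\gamma}+\Lambda^{A_1}s^{1/3},\qquad\varphi_s=S_sh_0,\qquad\zeta=\inf\{s\ge t_0:\|\bar h_s-\varphi_s\|_\infty>m(s)\}.$$
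By (2.1), $\|\varphi_s-h_0\|_\infty\lesssim\Lambda^{2A_0}s^{1/3}$. For $s\in[4t_0,t]$ we use the time step and the entropy level
$$\tau=\lfloor s\Lambda^{-a/2-3}\rfloor,\qquad K(Z)=\Lambda^aZ^3/s^2 .$$
Here $Z\ge\sqrt{s\,m(s)}$ is a power of two. Call an event of $\eta$ in window $Z$ *$Z$-small* if its $\mu$-measure is at most $e^{-K(Z)}$. Proposition 2.7 applies with $K=K(Z)$ whenever $K(Z)\le2Z$.

*Step 1: cutting out a window.* Let $K(Z)\le2Z$. Suppose that $\mathbb P(\eta_u\in A,\zeta>u)\le p$ for all $8Z$-small $A$ and all $u\in[s'-\tau,s']$. Let $0\le G\le1$ depend on window $2Z$. We claim that, up to a negligible error,
$$\mathbb E[G(h_{s'});\zeta>s']\le\mathbb E[E_{4Z}Q_\tau G(h_{s'-\tau});\zeta>s'-\tau]+N^2p.\tag{2.4}$$
If $\mathbb P(\zeta\le t)$ and $p$ are negligible, the two expectations differ by a negligible amount.

To see this, apply Dynkin's formula to the nonnegative function $E_{4Z}Q_{s'-u}G$, stopped at $\zeta$. The drift is $(LE_{4Z}-E_{4Z}L)Q_{s'-u}G$. It depends on window $8Z$ and is $O(N)$. The commutator vanishes on functions of window $3Z$. By Proposition 2.7, the drift is therefore negligible outside an $8Z$-small set, and the claim follows.

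*Step 2: small sets are not visited.* We claim that $\mathbb P(\eta_{s'}\in A,\zeta>s')$ is negligible for every $Z$-small $A$ and $s'\in[s-\tau,s]$. We prove this for the sizes $8^iZ$ and the times $s'\in[s-(i+1)\tau,s]$, by downward induction on $i$. For some $i\le\Lambda$ we have $K(8^iZ)>2\cdot8^iZ$, and then small sets are empty.

For the induction step, write $Z$ for $8^iZ$ and $K$ for $K(Z)$. Let $G$ be the indicator that $\eta\in A$ and that $|h+s'/2-h_0|\le2m(s)$ on window $2Z$. With $u$ ranging over $[0,\tau]\cap N^{-1}\mathbb Z$, put
$$A'=\{\max_uE_{2Z}Q_u1_A\ge e^{-\Lambda^3}\},\qquad A''=\{\max_u|Q_u1_A-E_{2Z}Q_u1_A|\ge e^{-\Lambda^3}\}.$$
Then $\mu(A')\le e^{-K/2}$ and $\mu(A'')\le e^{-cK\log\Lambda}$. Outside $A'\cup A''$, the function $Q_u1_A$ is negligible for all real $u\le\tau$, because $Q_u\le CQ_{u'}$ when $0\le u'-u\le1/N$.

By the strong Markov property, $Q_\tau G(h)$ is at most the sum of three terms:

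- a negligible constant;
- the probability of visiting $A''$;
- the probability of staying in $A'$ throughout and ending with the height bound in $G$.

Integrate the last two terms over the $h$ which satisfy the same height bound at time $s'-\tau$. By stationarity and Proposition 2.8, the result is at most $e^{-cK\log\Lambda}$. Proposition 2.8 applies because $m(s)\le Z^2/s$ and $a/2=114$.

Thus $E_{4Z}Q_\tau G$ is negligible for such $h$ outside an $8Z$-small set, and (2.4) completes the induction step. The errors grow by a factor $N^C$ at each of at most $\Lambda$ steps, so they remain negligible.

*Step 3: $\zeta>t$ w.o.p.* Take $Z\asymp\Lambda\sqrt{s\,m(s)}$. Suppose that at time $s-\tau$ we have $\|\bar h-\varphi_{s-\tau}\|_\infty\le\delta\le m(s)$. Then $|S_\tau\bar h(0)-\varphi_s(0)|\le\delta$. By (2.1), the maximum defining $S_\tau\bar h(0)$ is attained in window $4Z$. W.o.p. this remains true when the outside of the window is resampled from $\mu$.

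Apply Proposition 2.9(b) with $K=2K(8Z)$. This is allowed because $m(s)\lesssim s^{1-\gamma}$. The conditional probability of its exceptional set, given window $4Z$, is negligible outside an $8Z$-small set. Use Steps 1 and 2 at every site, with $G$ the indicator that the bound below fails at that site. We find that, on $\{\zeta>s\}$ and up to negligible probability, the bound $\delta$ at time $s-\tau$ implies at time $s$ the bound
$$\delta+\Lambda^6s^{1/3}+\varepsilon\Lambda^Cm(s).$$

Any integer $s\in[8t_0,t]$ is reached from $[4t_0,8t_0]$ in $O(\Lambda^{a/2+4})$ such steps. Proposition 2.10 gives the initial bound. Hence w.o.p. $\zeta>s$ implies $\|\bar h_s-\varphi_s\|_\infty\le m(s)/2$. In unit time the heights change by at most $\Lambda^4$ w.o.p. Therefore $\zeta>t$ w.o.p.

*Step 4: the law.* Take $Z\asymp\Lambda^{A_1}t^{2/3}$ and define the function of max type
$$G_s(h)=t^{1/3}\,\mathbb E\,g\Big(\big(t^{-1/3}\max_{|x|\le2Z}(h(x)+d(x,s;x_i,t)+t/2)\big)_{i\le k}\Big).$$
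Let $s\ge t\Lambda^{-B_1}$, with $B_1$ a large constant. Then $K(Z)\le\Lambda^C$. Steps 1–3 and Proposition 2.9(a) give
$$\mathbb E\,G_s(h_s)=\mathbb E\,E_{4Z}P_\tau G_s(h_{s-\tau})+O(\varepsilon\Lambda^Ct^{1/3}).$$
Consider a profile that obeys the bound of Step 3 on window $4Z$ and is resampled outside. By Proposition 2.6(b), w.o.p. its maximizing paths to $(x_i,t)$ stay in window $Z$. So we may replace $E_{4Z}P_\tau G_s$ by $G_{s-\tau}$.

Iterate $O(\Lambda^C)$ times, down to a time $s_1\asymp t\Lambda^{-B_1}$. Since $G_{s_1}$ is Lipschitz,
$$\mathbb E\,G_t(h_t)=G_{s_1}(h_0-s_1/2)+O\big(m(s_1)+\varepsilon\Lambda^Ct^{1/3}\big).$$
The main term does not depend on $L$, and TASEP itself satisfies Assumption 2.1. Taking $B_1=3(A_1+B_0)$ proves the theorem. ∎

## 3 Estimates inherited from TASEP

### 3.1 Analytic continuation

By (2.2), the operators $L^0+zM$ are dissipative in $L^2$ for $z$ in a fixed complex neighbourhood $\mathcal U$ of $[0,1]$. Their semigroups are therefore contractions, also when killed outside a set.

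A *defect* is the application, at a given time and place, of a deterministic map which rearranges a block of bounded length according to its content. A *stirring* is a uniform permutation of such a block. The TASEP flow contracts the sup norm, so $j$ defects or stirrings alter the heights by $O(j)$.

**Lemma 3.1.** *Let $F(z)$ be a linear functional of the evolution under $L^0+zM$ during a time at most $t$, with $|F|\le N^C$ on $\mathcal U$. Suppose that for TASEP with any $j$ or fewer defects this functional has modulus at most $N^{-3j}$. Then $|F(1)|\le N^{C'}e^{-cj}$. If $F$ is the measure of an event, it suffices to check the hypothesis with stirrings in place of defects.*

*Proof.* The operator $M$ is a combination of $O(N)$ deterministic local maps with bounded coefficients. The kernel of each map is at most $C$ times that of a stirring. By the Dyson expansion, the $i$th Taylor coefficient of $F$ at $0$ is at most $(CNt)^iN^{-3j}\le2^{-j}$ for $i\le j$. Cauchy's estimate bounds the other coefficients. So $|F|\lesssim N^C2^{-j}$ on a small fixed disc. A fixed number of applications of the three circles theorem carries this bound to $z=1$. ∎

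*Proof of Proposition 2.7.* If $Z\ge\Lambda\tau$, a chain of clock rings crosses the distance $Z$ with probability at most $e^{-cZ\log\Lambda}$, which suffices. Otherwise put $Z'=\min(Z,\tau)$ and $J=Z'^3/\tau^2\ge\Lambda^2K$. We may assume that $G$ vanishes for $|h(0)|>2N$.

Let $\tilde h$ be $h$ resampled outside window $Y+Z$. We apply Lemma 3.1, with $j=\lfloor cJ/\Lambda\rfloor$, to
$$F(z)=\int_{|h(0)|\le N}\mathbb E\Big[\chi(h,\tilde h)\big(e^{s(L^0+zM)}G(h)-e^{s(L^0+zM)}G(\tilde h)\big)\Big]d\mathfrak m,\qquad|\chi|\le1 .$$
Run both profiles with the same clocks and the same defects. It suffices to show that they disagree in window $Y$ at time $s$ with probability at most $e^{-cJ}$.

Trace a disagreement backward in time. Between defects, follow a maximizing path of the larger profile. The profiles disagree all along this path. If we meet the block of a defect, they disagreed somewhere in that block just before, and we move there. This produces a path which crosses $[Y,Y+Z']$ or its mirror image. The weight of the crossing is at least the increment of $\max(h,\tilde h)$ along it, minus $Cj$.

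Put $m=\epsilon Z'^2/\tau$ with a small fixed $\epsilon$, so that $j=o(m)$. By Proposition 2.6(b) and random walk bounds, with probability $1-e^{-cJ}$ both centered profiles stay within $3m$ of $h_0(Y)$ on $[Y,Y+Z']\times[0,\tau]$. The weight of the crossing plus half its duration is then at least $-7m$. By Proposition 2.6(b) it is also at most $m-Z'^2/2\tau$, except with probability $e^{-cJ}$. For small $\epsilon$ these two bounds are incompatible. ∎

The next lemma is a probabilistic form of Oleinik's one-sided bound.

**Lemma 3.2.** *Let $K,\tau$ be as in Proposition 2.9, and let $\varrho$ be an integer with $\Lambda^{10}\le\varrho=N^{o(1)}$. Call $h$ steep if $|h(x+\varrho^3)-h(x)|\ge\varrho^2$ for some $x$. The probability that the stationary process is steep at more than $\varrho^4K$ integer times in $[0,\tau]$ is at most $e^{-c\Lambda K}$.*

*Proof.* Let $\ell^*$ be the least number of the form $2^i\varrho^3$ exceeding $\Lambda^3\varrho^2K$. By stationarity, we may discard the event that a slope $1/2\varrho$ occurs over a length $\ell^*$ at one of the times. Put $\theta=1/(2\Lambda\varrho)$. At each steep time there is then a kink,
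$$|h(x+2\ell)-2h(x+\ell)+h(x)|\ge\theta\ell,$$
at one of the scales $\ell=2^i\varrho^3<\ell^*$. So one scale and one sign occur at $n\gtrsim\varrho^4K/\Lambda$ times. The process $-h_{\tau-s}$ also satisfies Assumption 2.1, so we may assume that the kinks are concave.

Consider TASEP with at most $j=\lceil\Lambda K\rceil$ defects, and put $s_\ell=\lceil2\ell/\theta\rceil$. The second differences of $S_{s_\ell}h$ at scale $\ell$ are at least $-\theta\ell/2$. Hence a concave kink at a time $s\ge s_\ell$ requires one of two things in $[s-s_\ell,s]$. Either there are $c\theta\ell$ defects, or the event of Proposition 2.6(b) fails with $m=\theta\ell/16$.

The first alternative accounts for $O(j\theta^{-2})=o(n)$ times, and also $s_\ell=o(n)$. The second has probability at most $e^{-c\theta^2\ell}$ and must occur in $cn/s_\ell$ disjoint time intervals. The total probability is at most $e^{-c\theta^3n}\le N^{-3j}$.

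The indicator that the number of kinked times is at least $n$ is a trigonometric polynomial in that number, with at most $N$ terms. Each term is evaluated by a product of $L^2$ contractions. So Lemma 3.1 applies. ∎

### 3.2 Loss of entropy

*Proof of Proposition 2.8.* The measure of the event is a matrix element of a killed semigroup. We may therefore use Lemma 3.1 with $j=\lceil\Lambda K\rceil$. Let $\mathbb P$ be stationary TASEP with at most $j$ stirrings, and put $I=[-Z,Z]$. It suffices to show that
$$\mathcal A=\{\eta_s\in A\text{ for all }s\le\tau,\quad\bar h_\tau-h_0\le2m\text{ on }I\}$$
has probability less than $e^{-K_1}$, where $K_1=\Lambda^3K$.

Suppose not. Then $\mathbb Q=\mathbb P(\cdot\,|\mathcal A)$ has relative entropy at most $K_1$. Under $\mathbb Q$, the relative entropy $H_I$ of $\eta_s|_I$ is at least $K$ at every time. We will contradict this. Write $[X]=\tau^{-1}\int_0^\tau\mathbb E_{\mathbb Q}X\,ds$.

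*Step 1: decomposition into scales.* Put $\kappa=\Lambda^{10}$. Choose powers of two with $100\kappa^2\le\ell_0<200\kappa^2$ and $\kappa^{14}\ell_1^{3/2}\asymp\tau$. For a dyadic block $B$ of length $\ell\in[\ell_0,\ell_1]$, let $S_B$ be the sum of the $\xi_x$ in $B$. If $\ell>\ell_0$, let $X_B$ be the difference of the sums over its two halves. If $\ell=\ell_0$, let $X_B$ be its whole configuration.

For $B\subset I$, let $\mathcal F_B$ be generated by the sums of all blocks of length $\ell$ on the ring and by the $X_{B'}$ of the earlier blocks of that length in $I$. Let $q_B$ and $p_B$ be the laws of $X_B$ given $\mathcal F_B$, under $\mathbb Q$ at time $s$ and under $\mu$. Let $\alpha_B$ be their total variation distance. With sums over blocks in $I$, set
$$\alpha=\sum_{|B|>\ell_0}\alpha_B,\qquad\alpha'=\sum_{|B|=\ell_0}\alpha_B,\qquad W=\sum_{|B|>\ell_0}\frac{X_B^2}{|B|}1_{\{X_B^2>\Lambda^3|B|\}}+\sum_{|B|=\ell_1}\frac{S_B^2}{\ell_1}.$$

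The relative entropy of $q$ with respect to $p$ is at most $\sum|q-p|(1+\log(1/p))$. For $\ell>\ell_0$ we have $\log(1/p_B)\lesssim\Lambda+(X_B^2+S_B^2)/\ell$. The Haar expansion of $S_B$ gives $\sum_{|B|=\ell}(S_B^2/\ell-C\Lambda^3)_+\lesssim W$ for each $\ell$. By the chain rule,
$$K\le[H_I]\lesssim[\Lambda^3\alpha+\ell_0\alpha'+\Lambda W]+\Lambda Z/\ell_1.\tag{3.1}$$

*Step 2: the height change bounds $W$.* Divide $I$ into pairs of sites $(x,x+1)$. The drift of $\bar h(x)$ is $\frac12(\xi_x\xi_{x+1}-\xi_x+\xi_{x+1})$. The sum of these drifts over the pairs of a block $B$ has $\mu$-conditional mean $e_B/4$ given $S_B$, where $e_B=(S_B^2-\ell)/(\ell-1)$. If $B_1,B_2$ are the halves of $B$, then
$$e_{B_1}+e_{B_2}-e_B=\frac{X_B^2-\mathbb E_\mu[X_B^2|S_B]}{\ell-2}.$$
Telescope over the scales. The expected total drift is at least $\mathbb E_{\mathbb Q}(cW-C\Lambda^3\alpha-C\ell_0\alpha')-CZ/\ell_1$.

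By the entropy inequality, the martingale part of the total height change has $\mathbb Q$-mean $O(\sqrt{K_1Z\tau}+K_1)$. The stirrings contribute $O(j)$. The height bound in $\mathcal A$ thus gives
$$[W]\lesssim Zm/\tau+\sqrt{K_1Z/\tau}+K_1/\tau+[\Lambda^3\alpha+\ell_0\alpha']+Z/\ell_1.\tag{3.2}$$

*Step 3: the smallest scale.* Let $f$ be the $\mathbb Q$-law of $\eta_s$, and let $\Phi$ be the probability flux along a jump $\eta\to\eta'$. Computing the path entropy forward in time gives $\int\sum(\sqrt\Phi-\sqrt{f(\eta)})^2ds\le K_1$. Computing it backward gives the same bound with $f(\eta')$. So the Dirichlet form of the square root of the density has time integral $O(K_1)$. By the Poincaré inequality,
$$[\alpha']\lesssim\sqrt{\ell_0ZK_1/\tau}.\tag{3.3}$$

*Step 4: erasing blocks.* Fix $\ell>\ell_0$. Put $u=\lceil\kappa^3\rceil\ell$ and $s_\ell=(\Lambda^8u)^{3/2}\le\kappa^6\ell^{3/2}$. For $B=[x,x+\ell]$ at time $s$, let $\theta=(h(x+u)-h(x-u))/2u$.

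- Call $B$ *ordinary* if $|\theta|\le\kappa/\sqrt\ell$, $|S_B|\le\frac12\kappa\sqrt\ell$, and no stirring occurs within distance $2\kappa^7\ell$ and time $s_\ell$.
- Call $B$ *tame* if the oscillation of $h$ on $B$ is at most $\kappa\sqrt\ell$.

The entropy inequality bounds the expected number of blocks which are not tame by $CK_1/\kappa^2$. It also bounds $\mathbb E_{\mathbb Q}\sum_B(S_B^2/\ell)1_{\{S_B^2>\kappa^2\ell/4\}}$ by $CK_1$. With Jensen's inequality, the time-averaged expected number of blocks which are not ordinary is therefore $O(K_1/\kappa^2+j\kappa^7s_\ell/\tau)=O(K_1/\kappa)$.

Let $B$ be ordinary and *convex*, meaning that $h(x+u)+h(x-u)\ge2h(x)$. Let $\mathsf d(y)$ be the largest weight of a path from $(y,s)$ to $(\lfloor x-\theta s_\ell\rfloor,s+s_\ell)$ which stays within $\kappa^7\ell$ of $x$. Say that $B$ is *erased* if
$$\min_\pm(h+\mathsf d)(x\pm u)>h(x)+\kappa\sqrt\ell+\max_B\mathsf d .$$
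This event depends only on the block sums and the nearby clocks.

By Proposition 2.6(b), w.o.p. the confinement of the paths does not matter. Apply Proposition 2.6(c) with time reversed. It bounds the two quantities $(h+\mathsf d)(x\pm u)-(h+\mathsf d)(x)$ from below by independent walks of $u$ steps with mean $o(\sqrt u)$. It also gives $\max_B\mathsf d\le\mathsf d(x)+2\kappa\sqrt\ell$. Since $\kappa\sqrt\ell=o(\sqrt u)$, the block is erased with $\mathbb P$-probability at least $\frac15$, given $\eta_s$.

If $B$ is erased, then all tame configurations in $B$ with the given sum lead to the same $\eta_{s+s_\ell}$. Indeed, every path from $B$ meets one of the two maximizing paths from $x\pm u$. At the first meeting point the latter path gives a strictly larger height.

*Step 5: entropy in erased blocks.* Let $\omega$ be the noise in $[s,s+s_\ell]$, and let $\mathsf a$ be its conditional relative entropy given $\eta_s$. Let $\mathsf b$ be the conditional relative entropy of $(\eta_s,\omega)$ given $\eta_{s+s_\ell}$. Then $\mathsf b=\mathsf a+H(\eta_s)-H(\eta_{s+s_\ell})$, where $H$ denotes relative entropy. By the chain rule, the time integral of $\mathsf a+\mathsf b$ is at most $3s_\ell K_1$.

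Let $q_B^\omega$ be the law of $X_B$ given $\mathcal F_B$ and $\omega$. The chain rule and Pinsker's inequality give $\mathbb E_{\mathbb Q}\sum_B\|q_B^\omega-q_B\|_{\rm TV}^2\le\mathsf a$.

Next, reveal $\omega$, the block sums, the set of erased tame blocks, and the configuration outside those blocks. By Step 4 this determines $\eta_{s+s_\ell}$, so the remaining relative entropy is at most $\mathsf b$. Under $\mathbb P$ the unrevealed blocks are independent and uniform among tame configurations. For ordinary blocks, conditioning on tameness changes $p_B$ negligibly. By the chain rule and convexity, up to a negligible error,
$$\mathbb E_{\mathbb Q}\sum_B1_{\{B\text{ erased, tame}\}}\|q_B^\omega(\cdot\,|\text{tame})-p_B\|_{\rm TV}^2\lesssim\mathsf b .$$
Therefore
$$\mathbb E_{\mathbb Q}\sum_{B\text{ erased}}\alpha_B\lesssim\sqrt{(\mathsf a+\mathsf b)Z/\ell}+K_1/\kappa^2 .$$

Divide the ordinary convex blocks into $O(\kappa^7)$ classes, within each of which the erasures are independent given $\eta_s$. For each class, $\exp\sum_B\alpha_B(\frac1{10}-1_{\{B\text{ erased}\}})$ has conditional $\mathbb P$-mean at most one. By the entropy inequality, the last display extends to all ordinary convex blocks, with an additional term $\kappa^7\mathsf a$.

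Concave blocks are treated in the same way, using the reversed process and $-h$. The times within $s_\ell$ of $0$ or $\tau$ contribute $O(Z/\ell_1)$ to the time average. Summing over the $O(\Lambda)$ scales and recalling the choice of $\ell_1$, we obtain
$$[\alpha]\lesssim\Lambda(Z/\ell_1+K_1/\kappa).\tag{3.4}$$

Finally, $\ell_0^2\sqrt{K_1Z/\tau}\le Z/\ell_1+\ell_0^4\ell_1K_1/\tau$, and $Z/\ell_1\lesssim\Lambda^{100}Zm/\tau$. So (3.1)–(3.4) give $K\lesssim\Lambda^{105}Zm/\tau+K/\Lambda^2$. This contradicts the assumption on $K$. ∎

## 4 Peaks and valleys

In this section we prove Proposition 2.9. We first need a way to discard rare local patterns.

A set is *sparse of range $\varrho$* if it is a union $\bigcup_xB_x$, where $B_x$ depends on the sites within distance $\varrho$ of $x$ and $\mu(B_x)\le e^{-c\Lambda^4}$. A *local kernel of range $\varrho$* is a mixture of compositions of boundedly many operations of two kinds:

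- running $L^0+zM$, $z\in[0,1]$, or its adjoint, for a time at most $\varrho$;
- permuting a block of length at most $\varrho$.

Such kernels preserve $\mathfrak m$.

Suppose we are given a sparse set $\mathcal B$ and $N^C$ local kernels $\mathcal K$, all of range $\varrho\ge\Lambda^4$. We can *enlarge* $\mathcal B$ to a sparse set of range $C\varrho$ outside which every $\mathcal K1_{\mathcal B}$ is negligible. Indeed, $\mathcal K1_{B_x}$ differs negligibly from its conditional expectation given the sites within $C\varrho$ of $x$. We discard the configurations where this expectation exceeds $e^{-\Lambda^3}$. We will enlarge only $O(\log\Lambda)$ times, so $c$ stays bounded below.

By the Cauchy–Schwarz inequality, an event of negligible $\mathcal K$-probability contributes to $\mathcal K\psi$ a negligible multiple of $\|\psi\|$. We omit such errors from the notation.

### 4.1 Gradients of the TASEP semigroup

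Let $\Lambda^{100}\le\tau\le t$, $r=\tau^{2/3}$ and $\ell=r\Lambda^{-10}$. With $W$ a two-sided Brownian motion, put
$$q(h,x)=\mathbb P\big(W(y)\ge h(x+y)-h(x)-\Lambda^4\text{ for }|y|\le\ell\big).$$
This measures how much $x$ resembles a peak of $h$.

Consider the scales $2^i\in[\ell^{1/2},\ell/4]$. Call such a scale *level* if $h(x+y)-h(x+2^i)\le\epsilon_02^{i/2}$ for all $y\in[2^i,2^{i+1}]$. Here $\epsilon_0$ is a small constant. Call $(h,x)$ *flat* if at least half of the scales are level.

**Lemma 4.1.** *(a) There is a sparse set $\mathcal B_0$ of range $C\tau$ such that, for $\theta\ge r^{-2}$ and all $w$,*
$$\sum_x\big\|1_{\mathcal B_0^c}\,1_{\{(h,x)\text{ flat or }q(h,x)\le\theta\}}\nabla_xP_\tau w\big\|^2\le\Lambda^C\theta r\,D(w).$$

*(b) There is a $c_2>0$ with the following property. If $(h,x)$ is not flat, $\Lambda^4\le R\le\ell^{1/5}$, $\|h'-h\|_\infty\le R$ and $|x'-x|\le R$, then*
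$$q(h,x)\,q(-h',x')\lesssim R^4\ell^{-2-2c_2}.$$

*Proof.* (a) Call $h$ *regular* if $|h(x)-h(y)|\le\Lambda^2|x-y|^{1/2}$ for $|x-y|\le\tau$. The irregular profiles form a sparse set. Let $\mathcal B_0$ be its enlargement for $P_\tau$.

Run $h$ and $h^x$ with the same clocks. At time $\tau$ they differ by $2$ on an interval $J_x$, possibly empty. It consists of the points whose unique maximizer is $x$, so the $J_x$ are disjoint. Let $\Delta_x=w(h_\tau-2\cdot1_{J_x})-w(h_\tau)$. Then $\nabla_xP_\tau w=\mathbb E\Delta_x$. For $h\notin\mathcal B_0$, w.o.p. $h_\tau$ is regular and $J_x$ lies within $\Lambda^2r$ of $x$. We set $\Delta_x=0$ when this fails.

If $J_x$ contains $y$, then $h+d(\cdot,0;y,\tau)$ is maximal at $x$. Use Proposition 2.6(c) with time reversed. It shows that $h(x+\cdot)-h(x)$ then lies below $-B^-$ on $[0,\ell]$ and below $-B^+$ on $[-\ell,0]$. These two walks are independent. Removing their drifts costs w.o.p. a bounded likelihood ratio. The strong approximation [KMT] now gives $\mathbb P(J_x\ne\emptyset)\lesssim q(h,x)$, up to a negligible term. Hence
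$$|\nabla_xP_\tau w|^2\lesssim q(h,x)\,\mathbb E|\Delta_x|^2.\tag{4.1}$$

Lowering $h_\tau$ on $J_x$ moves one particle. For an interval $B$ of length $\lambda\ge\Lambda^5$, let $w_B(h)$ be the largest change of $w$ caused by moving one particle inside $B$. We claim that
$$\|1_{\rm regular}\,w_B\|^2\le\Lambda^C\lambda\sum_{y\in B}\|\nabla_yw\|^2.\tag{4.2}$$
In a regular profile, $B$ contains of order $\lambda$ particles and of order $\lambda$ holes, with gaps $O(\Lambda^4)$. Let $F(i,i')$ be the value of $w$ after moving the $i$th particle to the $i'$th hole. Effective resistances in this two-dimensional grid are $O(\Lambda)$. So the squared oscillation of $F$ is at most $C\Lambda$ times the sum of its squared increments.

Each increment is the effect of a transposition of range $O(\Lambda^4)$, applied after the particle has been moved. The move is itself a transposition and preserves $\mathfrak m$. After a change of variables, each short transposition therefore occurs $O(\lambda)$ times. Finally, one value of $F$ differs from $w(h)$ by a nearest-neighbour exchange. This proves (4.2).

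Assign each $J_x$ to an interval of dyadic length $\lambda\asymp\max(|J_x|,\Lambda^5)$, taken from a cover of bounded overlap. By disjointness, each interval receives $O(\Lambda^5)$ of the $J_x$. So (4.2) gives $\int\sum_x\mathbb E|\Delta_x|^2d\mathfrak m\le\Lambda^CrD(w)$. With (4.1), this handles the case $q\le\theta$.

For the flat pairs, condition on a regular $h_\tau$. Then $-h_0$ is a TASEP started from $-h_\tau$. By Proposition 2.6(b,c), w.o.p. the increments of $h_0$ on $[x,x+\ell]$ dominate those of a walk with drift $-\Lambda^3r^{-1/2}$. For this walk the scales are level independently, each with probability $O(\epsilon_0)$. For small $\epsilon_0$, the pair $(h_0,x)$ is therefore flat with conditional probability at most $r^{-4}$. Only $O(\Lambda^2r)$ sites $x$ can contribute to a given interval. By (4.2), the flat pairs contribute at most $\Lambda^Cr^{-2}D(w)$.

(b) Put $\tilde h=h(x+\cdot)-h(x)$ and $R'=CR$. Up to a negligible term, the product is at most the probability that independent Brownian motions satisfy $W\ge\tilde h-R'$ and $W'\le\tilde h+R'$ on $[-\ell/2,\ell/2]$. The two half-lines are independent.

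On the right half-line, set $Y=R'+W$, $Y'=R'-W'$, $U=\frac12(W+W')$ and $V=\frac12(Y+Y')$. The event is $\{|U-\tilde h|\le V\}$, and $U$ is independent of $V$. Let
$$\mathcal I=\inf\Big\{\int\dot f^2:\ f(0)=0,\ |f-\tilde h|\le V\Big\}.$$
Shift $U$ by the minimizer, and apply the Cameron–Martin formula and Anderson's inequality, as in [KLL]. This gives
$$\mathbb P(|U-\tilde h|\le V\,|\,V)\le e^{-\mathcal I}\,\mathbb P(|U|\le V\,|\,V).$$
The last event is $\{Y,Y'\ge0\}$. Let $\mathbb E'$ be the expectation under which $Y$ and $Y'$ are independent Bessel(3) processes. The probability for the right half-line is at most
$$R'^2\,\mathbb E'\Big[\frac{e^{-\mathcal I}}{Y(\ell/2)Y'(\ell/2)}\Big]\lesssim\frac{R^2}\ell\big(\mathbb E'e^{-2\mathcal I}\big)^{1/2}.$$
The left half-line likewise gives $O(R^2/\ell)$. It remains to show that $\mathbb E'e^{-2\mathcal I}\lesssim\ell^{-c}$.

Let $n\asymp\log\ell$ be the number of scales. At least $n/4$ scales of one parity are not level. Such a scale adds $\epsilon_0^2/4$ to $\mathcal I$ if $V\le\frac14\epsilon_02^{i/2}$ on $[2^i,2^{i+1}]$. Given the past up to $2^{i-1}$, this has probability bounded below, provided that $Y,Y'\le C_02^{i/2}$ at that time.

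A Gaussian computation gives $\mathbb E'\exp(c\sum_i2^{-i}(Y^2+Y'^2)(2^{i-1}))\le C^n$. So for large $C_0$ the proviso fails at more than $n/8$ scales with probability at most $e^{-n}$. Successive conditioning now gives $\mathbb E'e^{-2\mathcal I}\lesssim e^{-cn}$. ∎

### 4.2 The Newton iteration

We now consider functions of $(s,h)$, and all norms include an integration over $s\in\mathbb R$. For $z\in[0,1]$ put
$$\mathcal L_z=\partial_s+L^0+zM,\qquad\Pi_T^z=(1-T\mathcal L_z)^{-1}.$$
The kernel $\Pi_T^z$ runs the dynamics for an exponential time of mean $T$. Let $\|\cdot\|_{D'}$ be the norm dual to $\|\cdot\|_D$. For $y=T\Pi_T^z\phi$, the energy inequality reads
$$\|y\|_D+T^{-1/2}\|y\|\lesssim\min(\|\phi\|_{D'},T^{1/2}\|\phi\|).\tag{4.3}$$
We also have
$$T^{-1}\langle u,u-\Pi_T^zu\rangle\asymp\|\Pi_T^zu\|_D^2+T^{-1}\|u-\Pi_T^zu\|^2.\tag{4.4}$$
By the resolvent identity, (2.2) and (4.3), the quantities (4.4) for different $z$ are comparable. Define
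$$|\!|\!|u|\!|\!|_T^2=T^{-1}\langle u,u-\Pi_T^0u\rangle+N^{-20}\|u\|^2 .$$
The last term absorbs negligible errors. The resolvent identity also gives
$$\|(\Pi_T^z-\Pi_T^{z'})u\|_D\lesssim|z-z'|\,|\!|\!|u|\!|\!|_T.\tag{4.5}$$
All these statements hold for the adjoints as well.

Let $T\ge\Lambda^{10}$ and $R=CT\Lambda^3$, and let $\Pi$ be $\Pi_T^z$ or its adjoint. Take two profiles which differ by a rearrangement near $x$, and let them make a step of $\Pi$ with the same clocks. Let $\hat\psi$ and $\hat\psi'$ be the values of a function $\psi$ after the step. W.o.p. the final profiles differ only inside $[x-R,x+R]$. If $E$ averages over the permutations of that block, then $|\hat\psi'-\hat\psi|$ is at most the sum of the two final values of $|\psi-E\psi|$. Writing permutations as products of adjacent transpositions gives
$$\delta_x\Pi\psi\le\sum_{i\le R^C}\mathcal K_{x,i}|\nabla_{x_i}\psi|,\qquad\int\sum_x\max\mathbb E|\hat\psi'-\hat\psi|^2\le T^CD(\psi).\tag{4.6}$$
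Here $|x_i-x|\le R$, the $\mathcal K_{x,i}$ are local kernels which w.o.p. change all heights by $O(R)$, and the maximum is over the rearrangements defining $\delta_x$. For the second bound we use that the exceptional event, a long chain of clock rings, stays negligible given either final profile. This holds because the reversed process also has bounded rates.

**Proposition 4.2.** *There are $T$ with $\varepsilon^{-2}\le T=N^{o(1)}$ and a sparse set $\mathcal B$ of range $T$ such that, for all $u$ and $w$,*
$$\sum_x\big\langle1_{\mathcal B^c}\,\delta_x\Pi_T^{1*}u,\ |\nabla_x\Pi_T^0w|\big\rangle\le\varepsilon^2\,|\!|\!|u|\!|\!|_T\,|\!|\!|w|\!|\!|_T.$$

*Proof.* Write $\mathcal E_{\mathcal B}(y,v)=\sum_x\langle1_{\mathcal B^c}\delta_xy,|\nabla_xv|\rangle$. Given $z$, $T$ and a sparse $\mathcal B$ of range $T$, let $\beta$ be the best constant in
$$\mathcal E_{\mathcal B}(\Pi_T^{z*}u,\Pi_T^0w)\le\beta\,|\!|\!|u|\!|\!|_T\,|\!|\!|w|\!|\!|_T.$$
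Put $\tau=T^p$ and $T'=T^{2p}$, with $p$ a large constant. We will find a sparse $\mathcal B'\supset\mathcal B$ of range $T'$ whose constant at scale $T'$ satisfies
$$\beta'\lesssim z\beta^2+1/T.\tag{4.7}$$

Let $|\!|\!|u|\!|\!|_{T'}=|\!|\!|w|\!|\!|_{T'}=1$, $y=\Pi_{T'}^{z*}u$ and $v=\Pi_{T'}^0w$. By (4.4), $\|y\|_D+\|v\|_D\lesssim1$ and $\|\mathcal L_z^*y\|+\|\mathcal L_0v\|\lesssim T'^{-1/2}$. By (4.3),
$$\|y-\Pi_T^{z*}y\|_D+\|v-\Pi_T^0v\|_D\lesssim1/T,\qquad|\!|\!|y|\!|\!|_T+|\!|\!|v|\!|\!|_T\lesssim1.\tag{4.8}$$
So it suffices to bound $\mathcal E_{\mathcal B'}(\Pi_T^{z*}y,v)$.

Write $M^*y=\phi_1+\phi_2$, where $\phi_1$ retains $M_x^*y$ on those classes of rearrangements of the block at $x$ which do not meet $\mathcal B$. Put
$$y_1=zT'\Pi_{T'}^{0*}\phi_1,\qquad y_0=y-y_1.$$
By (4.3), $\|y_1\|_D+T'^{-1/2}\|y_1\|\lesssim1$.

*The term $y_1$.* The proof of (2.2) gives $|\langle\phi_1,\psi\rangle|\lesssim\mathcal E_{\mathcal B}(y,\psi)$. Moreover $-\mathcal L_0^*y_1=z\phi_1-y_1/T'$ and $\langle y_1,\Pi_T^0y_1\rangle\ge0$. With (4.8), this yields
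$$T^{-1}\langle y_1,y_1-\Pi_T^{0*}y_1\rangle\le z\langle\Pi_T^0y_1,\phi_1\rangle\lesssim z(\beta+1/T)\,|\!|\!|y_1|\!|\!|_T.$$
Hence $|\!|\!|y_1|\!|\!|_T\lesssim z(\beta+1/T)$. Using the definition of $\beta$ a second time, we get $\mathcal E_{\mathcal B}(\Pi_T^{z*}y_1,v)\lesssim z\beta^2+1/T$.

*The term $y_0$.* We have $-\mathcal L_0^*y_0=(u-y_0)/T'+z\phi_2$, and the first summand has norm $O(T'^{-1/2})$. Duhamel's formula and the energy inequality give
$$v=e^{\tau\mathcal L_0}v+O(1/T),\qquad y_0=e^{\tau\mathcal L_0^*}y_0+z\int_0^\tau e^{s\mathcal L_0^*}\phi_2\,ds+O(1/T).$$
More precisely, both errors have $\|\cdot\|_D$-norm $O(\sqrt{\tau/T'})=O(\tau^{-1/2})$. The integral is negligible outside an enlargement of $\mathcal B$.

Apply Lemma 4.1(a) to TASEP and to its adjoint, with $\theta=r^{-1-c_2}$ and $T^C\theta$ respectively. Outside a sparse set $\mathcal B''$ of range $C\tau$ we obtain two bounds:

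- $\nabla v$ has norm $O(\tau^{-c})$ on the pairs $(h,x)$ which are flat or have $q(h,x)\le\theta$;
- $\nabla y_0$ has norm $O(T^C\tau^{-c})$ on the pairs with $q(-h^x,x)\le T^C\theta$.

Enlarge $\mathcal B''$ to $\mathcal B'$ for the kernels in (4.6). Pairs of the first kind contribute $O(T^C\tau^{-c})$ to $\mathcal E_{\mathcal B'}(\Pi_T^{z*}y_0,v)$, by (4.6) and $\|y_0\|_D\lesssim1$. For every other pair, Lemma 4.1(b) shows that the right side of the first bound in (4.6) only involves pairs of the second kind. These also contribute $O(T^C\tau^{-c})$. Taking $p$ large proves (4.7).

*Iteration.* Start from $T=\Lambda^{10}$ and $z=0$. By (4.5) and (4.7), increasing $z$ by $\delta$ and passing from $T$ to $T'$ gives
$$\beta'\le C_1(\beta+\delta)^2+C_1/T.$$
For $z=0$, (4.7) gives $\beta'=o(1)$. With $\delta\le1/(8C_1)$ we therefore reach $z=1$ in boundedly many steps, keeping $\beta\le1/(8C_1)$. After $i$ further steps with $\delta=0$ we have $2C_1\beta\le2^{-2^i}$. Stop when $2^i$ first exceeds $2(\log\Lambda)^2$. At that point $\varepsilon^{-2}\le T\le\exp((\log\Lambda)^C)$. ∎

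### 4.3 Proof of Proposition 2.9

(a) Suppose that the exceptional set has measure larger than $e^{-K}$. Let $f_0$ be the normalized indicator of the larger of the two parts on which the difference has a fixed sign. For $0\le s\le\tau'$ put
$$f_s=Q_s^*f_0,\qquad u=\sqrt f,\qquad v_s=P_{\tau'-s}G,$$
and set $u=0$ at other times. The entropy $\int f\log f\,d\mathfrak m$ starts below $K+1$ and stays above $-C\Lambda$. Hence $D(u)\lesssim K$.

We also have $|\!|\!|u|\!|\!|_T^2\lesssim K$. Indeed, the squared Hellinger distance between the laws $f_s(h)Q_{s'}(h,h')$ and $f_{s+s'}(h')Q_{s'}(h,h')$ is at most their relative entropy. The latter is the entropy lost between $s$ and $s+s'$.

By Duhamel's formula and (2.2), it suffices to show that
$$\sum_x\langle\delta_xf,|\nabla_xv|\rangle=o(\varepsilon K^{2/3}\tau^{1/3}).\tag{4.9}$$
We use throughout that $\delta_xf\lesssim u\,\delta_xu+(\delta_xu)^2$, and that $\Gamma(v)\lesssim1$ by (2.3).

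*Step 1: the energy of $v$.* We claim that
$$V:=\langle f,\Gamma(v)\rangle\lesssim\Lambda^4K^{1/3}\tau^{2/3}.\tag{4.10}$$
Cut time into at most $K+1$ pieces of length at most $\tau/K$. On a piece ending at $s_1$, let $y_s=\int_s^{s_1}P_{s'-s}\Gamma(v_{s'})\,ds'$. This is the conditional variance of $v_{s_1}$ under TASEP. By Proposition 2.6(b), $0\le y\le b:=C\Lambda^4(\tau/K)^{2/3}$.

For $\tilde y=y-y^2/4b$ we have, at each time,
$$(\partial_s+L^0)\tilde y\le-\tfrac12\Gamma(v)-\frac{\Gamma(y)}{4b},\qquad\langle f_s,M\tilde y_s\rangle\le\frac{\langle f_s,\Gamma(y_s)\rangle}{4b}+CbD(u_s).$$
So the piece contributes $O(b+b\int D(u_s)\,ds)$ to $V$. Summing over the pieces gives (4.10).

*Step 2: discarded times and configurations.* Take $T$ and $\mathcal B$ from Proposition 4.2. A space-time set $\mathcal S$ contributes $O(K+(K\int_{\mathcal S}f)^{1/2})$ to (4.9).

By Lemma 3.2 with $\varrho=\lceil T\rceil$, and since $f_0\le2e^K$, the expected time spent in steep profiles is $O(T^4K)$. If $h$ is not steep, a uniform permutation of a block of length $\varrho^3$ around $x$ realizes $B_x$ with probability at most $C\mu(B_x)$. The Poincaré inequality in these blocks then gives $\int_{\mathcal B}f\le T^CK$.

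So $\mathcal B$, together with the times within $T\Lambda^3$ of $0$ or $\tau'$, contributes at most $T^CK$. At the remaining times $f=\Pi_T^{1*}f$ and $v=\Pi_T^0v$, up to negligible errors.

*Step 3: linearizing $f$.* In the coupling of (4.6) for $\Pi_T^{1*}$,
$$\hat u'^2-\hat u^2=2u(\hat u'-\hat u)+2(\hat u-u)(\hat u'-\hat u)+(\hat u'-\hat u)^2.$$
By (4.4), $\int\mathbb E|\hat u-u|^2\lesssim TK$. By (4.6) and (2.3), the last two terms contribute at most $T^CK$ to (4.9). So we may replace $\delta_xf$ by $2u\,\delta_x\Pi_T^{1*}u$. Note that $\sum_x\|\delta_x\Pi_T^{1*}u\|^2\lesssim K$.

*Step 4: linearizing $u\nabla v$.* Put $w=ue^{i\lambda v}$ with $0<\lambda\le1/T$. Then $D(w)\lesssim K+\lambda^2V$.

For a step of $\Pi_T^0$, we have $|\hat w-w|\le|\hat u-u|+\lambda u|\hat v-v|$. The last term is needed only when the step starts and ends in $[0,\tau']$. The martingale property of $v$ bounds its mean square by $\lambda^2T\langle f,\Pi_T^0\Gamma(v)\rangle\lesssim\lambda^2T(V+TK)$. So $|\!|\!|w|\!|\!|_T^2\lesssim K+\lambda^2V$ as well.

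Couple the steps from $h$ and $h^x$, and put $\Delta_x=\hat v'-\hat v$. By (2.3) for fixed clocks, $\sum_x|\Delta_x|\lesssim1$. Expand the exponential and use $\lambda\hat u|\Delta_x|\lesssim|\hat w'-\hat w|+|\hat u'-\hat u|$. This gives
$$|\hat w'-\hat w-i\lambda w\Delta_x|\lesssim|\hat u'-\hat u|+\lambda|\hat w'-\hat w|+\lambda|\hat w-w|\,|\Delta_x|.$$
Take expectations and apply (4.6). We find that $u|\nabla_xv|$ and $\lambda^{-1}|\nabla_x\Pi_T^0w|$ differ by at most $T^C(\lambda^{-1}\sqrt K+\lambda\sqrt V)$, in the $L^2$ norm over $(x,s,h)$.

Now apply Proposition 4.2 to the real and imaginary parts of $w$, and take $\lambda=T^{-C-1}$. By (4.10), the left side of (4.9) is
$$O\big(T^{C'}K+\varepsilon^2\sqrt{KV}\big)=O\big(N^{o(1)}K+\varepsilon^2\Lambda^2K^{2/3}\tau^{1/3}\big).$$
Since $K\le\tau t^{-c_1}$, this proves (4.9).

(b) Apply (a), with $2K$ in place of $K$, to all integers $\tau'\le\tau$ and all functions $G=|h(0)-n|$ with integer $|n|\le3N$. Call a profile *good* if it avoids all the exceptional sets. By invariance of $\mathfrak m$, the following holds for all starting profiles outside a set of measure $e^{-K}$: w.o.p. the process is good at every integer time.

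Let $Y_s=S_{\tau-s}\bar h_s(0)$ and $b=C\Lambda^2(1+\varepsilon K^{2/3})\tau^{1/3}$. At a good time $s$, Proposition 2.6(b) gives $\mathbb E(|Y_\tau-Y_s|\,|\,h_s)\le b$.

Consider the first later integer time at which $Y$ has moved by $10b$. If that time is good, then with conditional probability at least $\frac45$ we have $|Y_\tau-Y_s|\ge5b$. This last event has probability at most $\frac15$. So such a good time exists with probability at most $\frac14$. W.o.p. $Y$ changes by less than $b$ in unit time. Iterating $\lceil\Lambda^3\rceil$ times gives $|Y_\tau-Y_0|\le12\Lambda^3b$ w.o.p. ∎

## Appendix A. The initial time span

We prove Proposition 2.10. Here the main estimates must not lose logarithms.

It suffices to treat one time $s_*\in[t_0,8t_0]$ and one site. By the finite speed of propagation we may use a ring of $Z\asymp s_*$ sites, with $Z/s_*$ a large constant. Close up the initial profile periodically, with oscillation at most $s_*^{0.6}$. Suppose that $\|\bar h_{s_*}-h_0\|_\infty>\frac12s_*^{1-\gamma}$ has probability $p\ge e^{-\Lambda^3}$. Let $\tilde{\mathbb E}$ be the expectation conditioned on this event.

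*Entropy balance.* The conditioned process has density $fg$ and flux $\Phi=fcg'$. Here $f$ is the unconditioned density, $pg$ is the conditional probability of the event, $c$ is the jump rate, and a prime denotes the value after the jump. With $\chi(x)=x-1-\log x\ge(\sqrt x-1)^2$, invariance of $\mathfrak m$ gives
$$\frac d{ds}\tilde{\mathbb E}\log f=-\int\sum\Phi\,\chi(f'/f)\,d\mathfrak m,\qquad\frac d{ds}\tilde{\mathbb E}\log g=\int\sum\Phi\,\chi(g/g')\,d\mathfrak m .$$
Zeros of $f$ and $g$ are handled by approximation.

Put $\mathcal H=\tilde{\mathbb E}\log(f/g)+C\Lambda^3$. This function is positive and decreasing, and it starts at $O(Z)$. It is within $O(\Lambda^3)$ of the relative entropy of $\eta_s$. Its rate of decrease $\iota=-\mathcal H'$ dominates both $\int\sum(\sqrt\Phi-\sqrt{fgc})^2d\mathfrak m$ and a constant multiple of $D(\sqrt{fg})$. Together with (2.2), this shows that if $|\nabla_xv|\le2$ for all $x$, then
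$$\Big|\frac d{ds}\tilde{\mathbb E}v-\tilde{\mathbb E}(\partial_s+L^0)v\Big|\lesssim\iota+\big(\iota\,\tilde{\mathbb E}\Gamma(v)\big)^{1/2}.\tag{A.1}$$

*Entropy raises the interface.* Use blocks of length $\ell\asymp s_*^{0.01}$ with sums $S_B$, and put $U=\tilde{\mathbb E}\sum_BS_B^2/\ell$. The Poincaré inequality gives
$$\mathcal H\lesssim U+\ell^3\iota+\Lambda Z/\ell,\qquad\tilde{\mathbb E}\sum_x\xi_x\xi_{x+1}\ge U-CZ/\ell-C\ell^2\sqrt{Z\iota}.$$
Apply (A.1) to $v=\sum_x\bar h(x)$, whose TASEP drift is $\frac12\sum_x\xi_x\xi_{x+1}$. For $s\in[s_*^{0.8},s_*]$ we obtain
$$c\,s\,\mathcal H(s)\le\tilde{\mathbb E}\sum_x(\bar h_s(x)-h_0(x))+Zs\,s_*^{-c}.\tag{A.2}$$

*Raising the interface costs entropy.* Let $s_i=40^{i-n}s_*$ for $0\le i\le n$, with $s_0\asymp s_*^{0.9}$. Put $a_0=\max h_0$ and $a_{i+1}=a_i+s_{i+1}^{1/2}$. At time $s_i$ define
$$Y_i=\frac1{s_i}\int_0^Z\Big(\max_x\big(\bar h(x)-(x-y)^2/s_i\big)-a_i\Big)_+dy .$$
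We claim that
$$\tilde{\mathbb E}Y_{i+1}\le\tfrac12\tilde{\mathbb E}Y_i+C\big(\mathcal H(s_i)-\mathcal H(s_{i+1})+1\big).\tag{A.3}$$

First consider TASEP on $[s_i,s_{i+1}]$, and write $\tau=s_{i+1}$. The *centered weight* of a path is its weight plus half its duration. Consider all paths from some $x$ to some $x'$ which stay within $4\tau$ of $x'$. Let $e(y)$ be the positive part of the maximum, over these paths, of
$$\text{centered weight}+\frac{(x-x')^2}{8\tau}-\frac{(x'-y)^2}{2\tau}.$$
Other paths can be cut at their last visit to a site $x$ at distance $4\tau$ from $x'$. Since TASEP heights decrease, they give $\bar h_{s_{i+1}}(x')$ at most $\bar h_{s_i}(x)-(x-x')^2/8\tau$. Hence
$$\max_{x'}\Big(\bar h_{s_{i+1}}(x')-\frac{(x'-y)^2}\tau\Big)\le\max_x\Big(\bar h_{s_i}(x)-\frac{(x-y)^2}{400s_i}\Big)+e(y).$$
The level sets of the maximum on the right are unions of intervals. They arise from those in $Y_i$ by dilating each interval by $20$, which multiplies the measure by at most $20$. So
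$$Y_{i+1}\le\tfrac12Y_i+X,\qquad X=\tau^{-1}\int(e(y)-\tau^{1/2})_+\,dy .$$

Suppose that $e(y)>\tau^{1/2}$. Split the maximizing path at its point farthest from $x'$, and use $\Psi_\tau(x)\ge x^2/5\tau$ for $|x|\le4\tau$. This yields an interval $I\ni y$ with integer endpoints and $\sqrt{\tau e(y)}\le|I|\le C\tau$. Inside $I$ there is a path whose centered weight exceeds the corresponding value of $-\Psi$ by $c|I|^2/\tau$.

By Proposition 2.6(b), this event has probability at most $e^{-c|I|^3/\tau^2}$. These events are independent for disjoint intervals. By the Vitali lemma, $X\lesssim\sum|I|^3/\tau^2$ for a disjoint family of such intervals. Summing over all families gives $\mathbb Ee^{\lambda X}\le2$ for a small constant $\lambda$.

Let $v_s=\log P_{s_{i+1}-s}e^{\lambda Y_{i+1}}$. We have shown that $v_{s_i}\le\frac\lambda2Y_i+\log2$.

Lowering $h$ at $x$ lowers $Y_{i+1}$ by at most $C(1+\Xi/\tau)$, where $\Xi$ is the extent of the chains of clock rings issuing from $x$. Both $e^{\lambda Y_{i+1}}$ and $e^{-C\lambda\Xi/\tau}$ decrease when rings are added. By the Harris inequality and $\mathbb E\Xi\lesssim\tau$, we get $-1\le\nabla_xv\le0$ for small $\lambda$. Therefore $(\partial_s+L^0)v\le-\frac13\Gamma(v)$, and (A.1) gives (A.3).

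*Conclusion.* By (A.2), $\mathcal H(s_i)\lesssim\tilde{\mathbb E}Y_i+Zs_*^{-c}$. By (A.3), the quantity $\tilde{\mathbb E}Y_i+C\mathcal H(s_i)$ then contracts by a fixed factor at each step, up to an error $O(Zs_*^{-c})$. It starts at $O(Z)$, and $n\asymp\log s_*$. Hence
$$\tilde{\mathbb E}Y_n+\mathcal H(s_*)\lesssim Zs_*^{-c}.$$

The entropy inequality now bounds the expected oscillation of $h_{s_*}$ by $O(s_*^{1-c/2})$. The spatial average of $\bar h_{s_*}-h_0$ has expected positive part $O(s_*^{1-c})$, by the bound on $Y_n$. Its expectation is at least $-s_*^{1-c}$, by (A.2). Thus $\tilde{\mathbb E}\|\bar h_{s_*}-h_0\|_\infty\lesssim s_*^{1-c/2}$. For $\gamma<c/2$ this contradicts the conditioning. ∎
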